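# Bounded forms on the Drinfeld tower and Banach representations of $\mathrm{GL}_2(F)$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Lue Pan used bounded differential forms on the first Drinfeld covering to attach to each Hodge line $L$ a nonzero admissible completion $B_L$ of a depth-zero supercuspidal representation of $\mathrm{GL}_2(\mathbb Q_p)$, for $p$ odd. We treat every finite extension $F/\mathbb Q_p$, every level of the tower, every weight and every $L$. We prove that $B_L$ is a nonzero completion with finitely presented reduction, that it lies in Pan's exact sequence, and that it determines $L$. For $F\neq\mathbb Q_p$ it is never admissible.

## 1. Introduction

### 1.1. The representations

Let $p$ be any prime and $F/\mathbb Q_p$ a finite extension with uniformizer $\varpi$. Put $G=\mathrm{GL}_2(F)/\varpi^{\mathbb Z}$. Let $E$ be a sufficiently large finite extension of $F(\sqrt\varpi)$, with uniformizer $\varpi_E$ and residue field $\kappa$.

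Let $\Omega=\mathbb P^1_E\setminus\mathbb P^1(F)$, with coordinate $z$. Let $X\to\Omega$ be any level of the Drinfeld tower, taken modulo $\varpi^{\mathbb Z}$. This is a $G$-equivariant étale Galois covering. Its group $\Delta$ is a finite quotient of the unit group of the quaternion division algebra over $F$.

Fix an absolutely irreducible representation $\rho$ of $\Delta$ of dimension $r>1$, and let $\pi$ be its Jacquet–Langlands transfer. Up to an unramified unitary twist, every supercuspidal representation with unitary central character arises in this way. Let $\mathcal V$ be the vector bundle on $\Omega$ whose sections are the $\Delta$-equivariant functions $X\to\rho^\vee$. The derivation $\partial=d/dz$ acts on $\mathcal V$.

Fix $k\ge0$ and a continuous character $\mu:F^\times\to E^\times$ with $\mu(\varpi)^2=\varpi^{-k}$. Let $\mathcal N$ and $\mathcal P$ be the bundle $\mathcal V$ with the following actions of $g=\begin{pmatrix}a&b\\c&d\end{pmatrix}$:

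$$\begin{aligned}
\mathcal N:\quad (g^{-1}f)(\xi)&=\mu(\det g)\,(cz+d)^k f(g\xi),\\
\mathcal P:\quad (g^{-1}f)(\xi)&=\mu(\det g)(\det g)^{k+1}(cz+d)^{-k-2}f(g\xi).
\end{aligned}$$

By Bol's identity, $\theta=\partial^{k+1}:\mathcal N\to\mathcal P$ is equivariant. For $k=0$ and $\mu=1$, this is the $\rho$-part of the de Rham complex of $X$.

Put $\Pi=\mathcal P(\Omega)^*$, the strong dual. By a theorem of Colmez–Dospinescu–Nizioł, recalled in §2,

$$\big(\mathcal P(\Omega)/\theta\mathcal N(\Omega)\big)^*=D\otimes\pi_k\subset\Pi. \tag{1}$$

Here $\dim_E D=2$ and $\pi_k=\pi\otimes W$, where $W$ is a twist of $\mathrm{Sym}^kE^2$. For a line $L\subset D$, the *Breuil–Strauch representation* is
$$\Pi_L=\Pi/(L\otimes\pi_k).$$

Let $\widehat\pi_k$, $H$ and $B_L$ be the universal unitary completions of $\pi_k$, $\Pi$ and $\Pi_L$. They are constructed below. The dual of $H$ is the space $M\subset\mathcal P(\Omega)$ of forms with bounded $G$-orbit. The dual of $B_L$ is the subspace $M_L\subset M$ annihilated by $L\otimes\pi_k$. In Pan's setting, Schikhof duality therefore identifies $B_L$ with the representation of [Pan, Definitions 1.3–1.4] for the line $\mathcal L=L^\perp$.

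### 1.2. Previous results

For $F=\mathbb Q_p$, the following is known.

* Pan [Pan, Theorem 1.6, Corollary 1.7] treats $p$ odd, $k=0$ and the first covering. He shows that $B_L$ is a nonzero admissible completion of $\pi$, computes its reduction, and proves that $0\to\widehat\pi\to H\to B_L\to0$ is exact.
* Dospinescu–Le Bras [DLB], combined with Colmez–Dospinescu [CD], identify $B_L$ at all levels with a representation given by the $p$-adic Langlands correspondence. For higher weights, see also Vanhaecke [Va].
* Pei [Pei] uses [DLB] to extend Pan's exact sequence to all levels, with $k=0$.

For general $F$, Colmez–Dospinescu–Nizioł compute the de Rham cohomology of the tower [CDN1]. They also prove finite presentation and non-admissibility results for its mod $p$ étale cohomology [CDN2]. The locally analytic representations have been studied by Ardakov–Wadsley [AW], Qiu–Su [QS], Su [Su] and Li–Su–Wu [LSW].

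The results on $B_L$ rest on an explicit semistable model or on the $p$-adic Langlands correspondence for $\mathrm{GL}_2(\mathbb Q_p)$. To my knowledge, for $F\ne\mathbb Q_p$ it was not known even that $B_L\neq0$ for all $L$.

### 1.3. The new result

**Theorem.** *For all $F,\pi,k,\mu$ as above and every line $L\subset D$, the following hold.*

1. *There is an exact sequence of unitary Banach representations*
$$0\to L\otimes\widehat\pi_k\to H\to B_L\to0 .$$
*The representation $B_L$ is nonzero and is a completion of $\pi_k$.*
2. *$B_L$ has an invariant open bounded lattice $\Theta$ such that $\Theta/\varpi_E$ is a finitely presented smooth representation of $G$.*
3. *The map $\Pi_L\to B_L$ is injective. Thus every $\Pi_L$ has a continuous invariant norm.*
4. *$\mathrm{Hom}_G(\pi_k,B_L)$ is one-dimensional, $\mathrm{End}_G(B_L)=E$, and $\mathrm{Hom}_G(B_L,B_{L_1})=0$ for $L_1\neq L$.*
5. *If $F\ne\mathbb Q_p$, then $B_L$ is not admissible.*

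Morphisms of Banach representations are always assumed continuous.

The nonvanishing, the completion statement and the exact sequence of Pan and Pei thus hold over every $p$-adic field. Together with [DLB, CD], part 5 shows that in Pan's weight $k=0$, **$B_L$ is admissible if and only if $F=\mathbb Q_p$.** We do not reprove admissibility over $\mathbb Q_p$, and part 2 is less explicit than Pan's formulas for the first covering.

The proof has two main ingredients. First, we restrict to a free cocompact lattice $\Gamma\subset G$. Over the completed group ring of $\Gamma$, the spaces $\widehat\pi_k$ and $H$ are free of the same finite rank, and maps between finite free modules have closed image. Second, we prove injectivity of $L\otimes\widehat\pi_k\to H$ by cutting the Bruhat–Tits tree at an edge and computing a residue there.

## 2. Preliminaries

Write $u(b)=\begin{pmatrix}1&b\\0&1\end{pmatrix}$ and $\bar u(b)=\begin{pmatrix}1&0\\b&1\end{pmatrix}$. Put $N=u(F)$, $N_0=u(\mathcal O_F)$ and $K=\mathrm{SL}_2(\mathcal O_F)$.

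### 2.1. Known inputs

**(I1)** $G$ acts transitively on the geometric connected components of $X$, and $\Delta$ acts on them through the reduced norm [CDN1, §0.1]. Since $r>1$, it follows that $\partial$ is injective on $\mathcal V(\Omega)$.

**(I2)** $\partial\mathcal V(\Omega)$ is closed, and $H^1_{\rm dR}(\Omega,\mathcal V)\cong(D\otimes\pi)^*$ as Fréchet representations, with $\dim D=2$ [CDN1, Théorème 0.4]. The theorem is stated there over $\mathbb C_p$. It descends to $E$: the cohomology is a projective limit of finite-dimensional spaces, compatibly with scalar extension, and a representation that becomes $\pi^{\oplus2}$ after scalar extension is $\pi^{\oplus 2}$.

**(I3)** $\pi$ is compactly induced from a finite-dimensional representation of the stabilizer $J$ of a vertex or of an unoriented edge of the Bruhat–Tits tree $T$ (Kutzko; see [BH, §15]). The representation $\pi\otimes W$ is absolutely irreducible, with only scalar endomorphisms [Pr].

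**(I4)** $G$ contains a discrete cocompact subgroup $\Gamma$ acting freely on the vertices and unoriented edges of $T$. It is a free group [Se, II.1.5]. Every submodule of a free $\kappa[\Gamma]$-module is free (Cohn, Lewin; see [Co]). We fix such a $\Gamma$.

**(I5)** On an affinoid $U\subset\Omega$, elements $g$ close to $1$ act on $\mathcal O(X_U)$ by the Taylor series $\sum_i(gz-z)^i\partial^i/i!$.

Indeed, this series defines a lift of the action on $U$ that commutes with the finite group $\mathrm{Aut}(X_U/U)$. It differs from the given action by a homomorphism to that group. Such a homomorphism kills all $m$-th powers for some $m$, hence an open subgroup.

Consequently, on $\mathcal N(U)$ and $\mathcal P(U)$ we have, in operator norm, $g\to\mathrm{id}$ as $g\to1$ and $(u(-b)-1)/b\to\partial$ as $b\to0$.

**Dual data.** A prime denotes the object attached to $\rho^\vee$ and $\mu'(x)=x^{-k}\mu(x)^{-1}$. Everything we prove also applies to the primed objects. The formula $(f',f)\,dz$ gives perfect equivariant pairings $\mathcal N'\times\mathcal P\to\Omega^1$ and $\mathcal P'\times\mathcal N\to\Omega^1$.

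Let $W$ be the space of polynomials of degree $\le k$, with $G$ acting by the formula for $\mathcal N'$. Then $W'\cong W^\vee$ and $\pi'=\pi^\vee$. The map $f\mapsto(\phi\mapsto[\phi f\,dz])$ induces an equivariant isomorphism
$$\mathcal P(\Omega)/\theta\mathcal N(\Omega)\cong\mathrm{Hom}(W,H^1_{\rm dR}(\Omega,\mathcal V)).$$
To see this, filter by the subspaces $\partial^i\mathcal V(\Omega)$. The class $[z^s\partial^if\,dz]$ is zero for $s<i$ and equals $(-1)^ii!\,[f\,dz]$ for $s=i$. This proves (1), and shows that $\theta$ is a closed embedding on global sections.

### 2.2. Cochains on the tree

For a vertex $v$, let $U_v\subset\Omega$ be the inverse image of the closed ball of radius $1/2$ about $v$ in $T$. For an edge $e$ with origin $o(e)$ and target $t(e)$, the intersection $U_e=U_{o(e)}\cap U_{t(e)}$ is a circle. Let $\bar e$ be the reversed edge.

Choose, $\Gamma$-equivariantly, coordinates $w_e$ on $\mathbb P^1$ such that
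$$U_e=\{|w_e|=1\},\qquad U_{t(e)}\subset\{|w_e|\ge1\},\qquad w_{\bar e}=w_e^{-1}.$$
Let $\mathrm{res}_e$ denote the coefficient of $dw_e/w_e$.

Put $|z|_i=\min_{a\in F}|z-a|$, so that $|gz|_i=|\det g|\,|cz+d|^{-2}|z|_i$. Fix $\Delta$-invariant norms on $\rho$ and $\rho^\vee$. The pointwise norm $|f(\xi)|\,|z|_i^{j/2}$ is then $G$-invariant, where $j=-k$ for $\mathcal N,\mathcal N'$ and $j=k+2$ for $\mathcal P,\mathcal P'$. We use the corresponding supremum norms. A global section has bounded orbit if and only if its pointwise norm is bounded.

For $\mathcal F$ one of these four bundles, let $C^0(\mathcal F)=\prod_v\mathcal F(U_v)$. Let $C^1(\mathcal F)$ consist of the families $a_e\in\mathcal F(U_e)$ with $a_{\bar e}=-a_e$. Put $(\delta h)_e=h_{t(e)}-h_{o(e)}$. The kernel of $\delta$ is $\mathcal F(\Omega)$, and $\delta$ is surjective because $\Omega$ is Stein.

The subscript $c$ will mean finite support. The subscript $0$ will mean that the norms of the components tend to zero at infinity. Each $C^i_0(\mathcal F)$ is a unitary Banach representation.

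Let $\mathcal F^\dagger=\mathcal F^\vee\otimes\Omega^1$. For $a\in C^1_c(\mathcal F^\dagger)$ and $f\in\mathcal F(\Omega)$, put
$$\langle a,f\rangle=\sum_{\{e,\bar e\}}\mathrm{res}_e\big((a_e,f)\,dz\big).$$
By the residue theorem this vanishes on $\delta C^0_c$. Integration by parts gives $\langle\theta a,f\rangle=\pm\langle a,\theta f\rangle$.

**Lemma 2.1 (Serre duality).** *The pairing identifies $C^1_c(\mathcal F^\dagger)/\delta C^0_c(\mathcal F^\dagger)$ with $\mathcal F(\Omega)^*$. Every linear form on this quotient that is continuous on each $\mathcal F^\dagger(U_e)$ comes from a unique element of $\mathcal F(\Omega)$.*

*Proof.* Let $U_m$ be the union of the $U_v$ over a ball of radius $m$. By Tate acyclicity, the quotient is the inductive limit of the Banach spaces
$$Z_m=\Big(\bigoplus_e\mathcal F^\dagger(U_e)\Big)\Big/\mathcal F^\dagger(U_m),$$
where $e$ runs over the edges entering the ball. Since $\mathcal O(U_m)$ is a principal ideal domain, we may take $\mathcal F=\mathcal O$ when studying $Z_m$.

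The Mittag-Leffler decomposition gives the basis $1,\ w_e^{-s}$ ($s\ge1$) of $\mathcal O(U_m)$. It also gives a basis of $Z_m$, consisting of the forms $w_e^{s-1}dw_e$ on $U_e$ and of $dw_{e_1}/w_{e_1}$ on one fixed circle. These bases become dual after subtracting from $w_e^{-s}$, for $e\ne e_1$, its value at $w_{e_1}=0$. The first basis tends to zero in $\mathcal O(U_{m-1})$.

Hence $Z_m$ injects into $\mathcal F(U_m)^*$, and $\mathcal F(U_{m-1})^*$ maps continuously into $Z_m$. Moreover, an element of $Z_m^*$ is a series with bounded coefficients, which converges on $U_{m-1}$. The restriction maps have dense image, so both assertions follow on passing to the limit. ∎

The proof shows that $\Pi=C^1_c(\mathcal N')/\delta C^0_c(\mathcal N')$ topologically. A continuous $G$-map from $C^1_c(\mathcal N')$ to a unitary Banach space has the same norm on every summand, so it extends to $C^1_0(\mathcal N')$. Therefore
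$$H=C^1_0(\mathcal N')\big/\overline{\delta C^0_0(\mathcal N')},$$
and $B_L$ is the quotient of $H$ by the closure of the image of $L\otimes\pi_k$. Lemma 2.1 and the maximum principle on $U_v$ give $H^*=M$ and $B_L^*=M_L$.

### 2.3. Vanishing of bounded sections

For $\varrho\in|\varpi|^{1/2+\mathbb Z}$, put $\Omega_\varrho=\{z\in\Omega:|z|\le\varrho\}$. The union of the $U_v$ over any half-tree is a $G$-translate of $\Omega_\varrho$. Part (a) of the next lemma is classical; compare [Te].

**Lemma 2.2.**

*(a) Let $j\ge2$, and let $f\in\mathcal O(\Omega)$ satisfy $|f|\le C|z|_i^{-j/2}$. If $\mathrm{res}_e(z^sf\,dz)=0$ for all $e$ and all $0\le s\le j-2$, then $f=0$.*

*(b) A bounded global section of $\mathcal N$ is zero.*

*(c) A section of $\mathcal N$ on $\Omega_\varrho$ whose pointwise norm tends to zero as $|z|_i\to0$ is zero.*

*Proof.* Let $f\in\mathcal O(\Omega_\varrho)$ satisfy $|f|\le C|z|_i^{-j/2}$. Assume either that $j\le0$, or that $j\geq 2$ and the residues in (a) vanish. We claim that $f$ extends to the disc $|z|\le\varrho$.

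Take a small $\varepsilon\in|\varpi|^{1/2+\mathbb Z}$. On $\{|z|\le\varrho,\ |z|_i\ge\varepsilon\}$ write $f=f_\infty+\sum_af_a$. Here $f_a$ is the principal part on the circle $|z-a|=\varepsilon$, with $a\in F$. The term $f_\infty$ is the nonnegative part of the Laurent series on $|z|=\varrho$, so it is independent of $\varepsilon$. We have
$$|f_a(z)|\le C\varepsilon^{-j/2}(\varepsilon/|z|_i)^{\max(1,j)}.$$
This tends to zero with $\varepsilon$, so $f=f_\infty$ and the claim follows.

In (a), $f$ is therefore entire and $O(\varrho^{-j/2})$ on $|z|=\varrho$. Hence $f=0$.

For (b) and (c), let $f$ be a coordinate of the section. It is a root of $\prod_{d\in\Delta}(Y-df)$, whose coefficients $c_s$, $s\ge1$, are functions on the base satisfying $|c_s|\le C|z|_i^{sk/2}$. By the claim they extend across $F$.

In (c), and in (b) with $k>0$, the $c_s$ vanish at the $F$-points of the disc. They are therefore zero, and so is $f$. In (b) with $k=0$, they are bounded entire functions, hence constant. The section is then locally constant, and is zero by (I1). ∎

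## 3. The completed group ring

Let $R^\circ$ be the $\varpi_E$-adic completion of $\mathcal O_E[\Gamma]$. Put $R=R^\circ[1/p]$ and $\Lambda=\kappa[\Gamma]$. Every unitary Banach representation of $G$ is an $R$-module. The rank of a finite free $R$-module $Y$ is $\dim_E(E\otimes_RY)$.

**Proposition 3.1.** *A finitely generated submodule $Y\subset R^m$ is closed, and $Y^\circ=Y\cap(R^\circ)^m$ is finite free over $R^\circ$. In particular, direct summands of $R^m$ are free.*

*Proof.* Choose $\phi_0:(R^\circ)^s\to(R^\circ)^m$ whose image spans $Y$. We construct maps $\phi_1,\phi_2,\dots$ inductively.

By (I4), the reduction $\bar\phi_i$ has free image. Its kernel is therefore a free direct summand of $\Lambda^s$ with a free complement. Lift an adapted basis to $(R^\circ)^s$. Define $\phi_{i+1}$ by dividing by $\varpi_E$ the images of the basis vectors that lift the kernel, and keeping the other images.

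Then $\mathrm{im}\,\phi_i\subset\mathrm{im}\,\phi_{i+1}\subset Y^\circ$. If $x\in(R^\circ)^m$ and $\varpi_Ex=\phi_i(w)$, then $\bar w\in\ker\bar\phi_i$, so $x\in\mathrm{im}\,\phi_{i+1}$. Hence $Y^\circ=\bigcup_i\mathrm{im}\,\phi_i$.

The image $\bar Y\subset\Lambda^m$ of $Y^\circ$ is free, and it is an increasing union of submodules with $s$ generators. If its rank exceeded $s$, one of these submodules would contain $s+1$ basis vectors and would surject onto $\Lambda^{s+1}$. Tensoring with $\kappa$ shows that this is impossible.

Lift a finite basis of $\bar Y$ to $Y^\circ$. The unit ball of the closure of $Y$ also has reduction $\bar Y$. By completeness, the lifts form an $R^\circ$-basis of that unit ball. Since they lie in $Y$, the proposition follows. ∎

The next proof is an equivariant version of the Cartan–Serre–Kiehl finiteness argument.

**Proposition 3.2.** *The map $\delta:C^0_0(\mathcal N')\to C^1_0(\mathcal N')$ has a continuous $R$-linear left inverse, and its cokernel $H$ is finite free over $R$.*

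*Proof.* For Banach spaces $Y_1,Y_2$, call a map $c_0(\Gamma,Y_1)\to c_0(\Gamma,Y_2)$ a *convolution* if it has the form
$$(\Phi f)(\gamma)=\sum_\eta\Phi_\eta f(\gamma\eta),\qquad\|\Phi_\eta\|\to0.$$
Convolutions also act on bounded functions. Call $\Phi$ *compact* if each $\Phi_\eta$ is compact. Compact convolutions form an ideal, and each is a norm limit of convolutions factoring through finite free $R$-modules. Since $\Gamma$ acts freely on $T$ with finite quotient, $\delta$ is a convolution.

*Step 1: $\delta$ is invertible modulo compact convolutions.* Trivialize $\mathcal N'$ on the $U_v$, compatibly with $\Gamma$. Then
$$\mathcal N'(U_v)=E^r\oplus\bigoplus_{t(e)=v}Y_e,\qquad Y_e=\big(w_e^{-1}E\langle w_e^{-1}\rangle\big)^r.$$
The restriction of $Y_e$ to any other boundary circle of $U_v$ is compact, because $|w_e|>1$ there. Modulo compact convolutions, $\delta$ is therefore the direct sum, over unoriented edges, of the maps
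$$Y_e\oplus Y_{\bar e}\to\mathcal O(U_e)^r,\qquad(f_1,f_2)\mapsto f_1-\tau_ef_2,$$
where $\tau_e$ is the transition matrix.

Let $p_+$ be the projection onto positive powers of $w_e$. Its commutator with $\tau_e$ is compact, as one sees by approximating $\tau_e$ by Laurent polynomials. Hence $p_+\tau_e$ is invertible on $Y_{\bar e}$ modulo compact operators, with inverse $p_+\tau_e^{-1}$. So each displayed map is invertible modulo compact operators.

*Step 2: a left inverse.* Absorbing a small error by a geometric series, we obtain convolutions $Q$, $\alpha:C^0_0\to R^s$ and $\beta:R^s\to C^0_0$ with $Q\delta=1-\beta\alpha$. Consider
$$\Phi=(1-\alpha\beta,\ \delta\beta):R^s\to R^s\oplus C^1_0.$$
It is injective on bounded functions. Indeed, if $\Phi f=0$, then $\beta f=0$ by Lemma 2.2(b), so $f=\alpha\beta f=0$.

The maps $\psi\Phi$, for $\psi$ a convolution with target $R$, form a submodule of $\mathrm{Hom}_R(R^s,R)$. The continuous dual of the latter is $\ell^\infty(\Gamma,E^s)$, so this submodule is dense by Hahn–Banach. A dense submodule of a finite free $R$-module contains a basis, since a small perturbation of a basis is a basis.

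Thus $1=\psi_1(1-\alpha\beta)+\psi_2\delta\beta$ for some convolutions $\psi_1,\psi_2$. Multiplying on the right by $\alpha$ gives $\alpha=\Psi\delta$, where $\Psi=\psi_1\alpha Q+\psi_2(1-\delta Q)$. Hence $Q_1=Q+\beta\Psi$ is a left inverse of $\delta$.

*Step 3: finiteness.* The idempotent $\epsilon=1-\delta Q_1$ is compact by Step 1, and its image is isomorphic to $H$. Choose $\phi$ close to $\epsilon$ and factoring through some $R^m$. Then $\epsilon\phi\epsilon$ is invertible on $\mathrm{im}\,\epsilon$, so $H$ is a direct summand of $R^m$. Apply Proposition 3.1. ∎

## 4. A presentation of $H$

By (I3), $\pi_k=\text{c-Ind}_J^G\sigma=\bigoplus_{y\in G/J}\sigma_y$ with $\dim\sigma<\infty$. We regard each $y$ as a vertex or an edge. The completion $\widehat\pi_k$ is the $c_0$-sum of the $\sigma_y$. It is free over $R$ of some rank $n>0$. Likewise $\pi_k'=\text{c-Ind}_J^G\sigma^\vee$, and there is a standard pairing $\widehat\pi_k\times\widehat\pi'_k\to E$.

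**Lemma 4.1.**

*(a) $\mathrm{End}_G(\widehat\pi_k)=E$, and every invariant pairing of $\pi_k$ with $\pi_k'$ is a multiple of the standard one.*

*(b) $(\pi_k)_N=0$, and $\pi_k$ has no nonzero finite-dimensional quotient as a representation of the Borel subgroup.*

*(c) For every $y$ and every conjugate $N^*$ of $N$, the coinvariants of $\sigma_y$ under $N^*\cap G_y$ vanish. Some element of the augmentation ideal of $E[N^*\cap G_y]$ acts as the identity on $\sigma_y$.*

*Proof.* (a) The $J$-orbits in $G/J$ are finite, and $\mathrm{Hom}_J(\sigma,\pi_k)=\mathrm{End}_G(\pi_k)=E$. So only the trivial orbit contributes, and $\mathrm{Hom}_J(\sigma,\prod_y\sigma_y)=E$. Both assertions follow.

(b) As an $N$-module, $\pi_k$ is filtered by copies of $\pi$, and $\pi_N=0$. On a finite-dimensional Borel quotient, $(u(b)-1)^{k+1}=0$ for small $b$. By conjugation this holds for all $b$. A nonzero such quotient would therefore have nonzero $N$-coinvariants.

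(c) These coinvariants are a direct summand of $(\pi_k)_{N^*}=0$. The last assertion is Nakayama's lemma over a commutative ring. ∎

Put $A=D\otimes\widehat\pi_k$. The inclusion (1) induces $\iota:A\to H$. Let $S=\ker\iota$.

**Proposition 4.2.** *The map $\iota$ is surjective. Both $H$ and $S$ are free of rank $n$ over $R$, and $S$ is a direct summand of $A$.*

*Proof.* We first adapt an argument of [Pan, §14]. If $f\in M$ annihilates $D\otimes\pi_k$, then $f=\theta h$ with $h\in\mathcal N(\Omega)$. Since $\theta$ is a closed embedding, $h$ has bounded orbit, so $h=0$ by Lemma 2.2(b). Thus $\iota$ has dense image. It is surjective by Propositions 3.1 and 3.2.

The rank of $H$ is $\dim M^\Gamma=h^0(\mathcal P)$, where cohomology is taken on the Mumford curve $\Gamma\backslash\Omega$, of genus $g_\Gamma$. Invariant sections are bounded, so Lemma 2.2(b) and Serre duality give $h^0(\mathcal N)=h^1(\mathcal P)=0$.

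Since $\mathcal V$ is flat, $\mathcal N$ has degree $-rk(g_\Gamma-1)$ and $\mathcal P$ has degree $r(k+2)(g_\Gamma-1)$. By Riemann–Roch,
$$h^0(\mathcal P)=h^1(\mathcal N)=r(k+1)(g_\Gamma-1).$$
As $\Omega$ is Stein, taking $\Gamma$-cohomology and using (1) gives an exact sequence
$$0\to H^0(\Gamma\backslash\Omega,\mathcal P)\to\big((D\otimes\pi_k)^*\big)^\Gamma\to H^1(\Gamma\backslash\Omega,\mathcal N)\to0.$$
The middle term has dimension $2n$. So $H$ has rank $n$, the surjection $\iota$ splits over $R$, and $S$ is free of rank $n$. ∎

We next realize elements of $S$ as forms. Represent $x\in D\otimes\pi_k$ by $a\in C^1_c(\mathcal N')$. Since $x$ kills $\theta\mathcal N(\Omega)$, Lemma 2.1 gives $\theta a=\delta b$ for a unique $b\in C^0_c(\mathcal P')$.

Make such choices on a basis of $D\otimes\sigma$, translate them by representatives of $G/J$, and extend by linearity and continuity. We obtain bounded linear maps
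$$a:A\to C^1_0(\mathcal N'),\qquad b:A\to C^0_0(\mathcal P'),\qquad\theta a=\delta b,$$
such that $a(x)$ represents $\iota(x)$. They have the following property.

**(Loc)** For $x\in D\otimes\sigma_y$, the supports of $a(x)$ and $b(x)$ lie within a distance of $y$ that is bounded independently of $x$ and $y$.

For $x\in A$, choose $h\in C^0(\mathcal N')$ with $\delta h=a(x)$. Then $b(x)-\theta h$ is a global section of $\mathcal P'$. Its class
$$\mathrm{cl}(x)\in\mathcal P'(\Omega)/\theta\mathcal N'(\Omega)=(D'\otimes\pi_k')^*$$
does not depend on $h$.

**Lemma 4.3.** *There is a perfect pairing $D\times D'\to E$ whose tensor product $[\ ,\ ]:A\times A'\to E$ with the standard pairing satisfies $\mathrm{cl}(x)(x')=[x,x']$ for all $x\in A$ and $x'\in D'\otimes\pi_k'$. In particular, $\mathrm{cl}$ is injective.*

*Proof.* On $D\otimes\pi_k$, the class is independent of the finitely supported representative $a$. Indeed, adding $\delta h_0$ to $a$ adds $\theta h_0$ to $b$ and $h_0$ to $h$. So $\mathrm{cl}$ is equivariant there. By Lemma 4.1(a), the formula holds on $D\otimes\pi_k$ for some pairing of $D$ with $D'$.

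Fix $x'$, with finitely supported cochains $a',b'$. If $a(x)$ and $b(x)$ vanish on a large enough ball, then $h$ glues to a section over that ball, and
$$\mathrm{cl}(x)(x')=-\langle a',\theta h\rangle=\pm\langle\delta b',h\rangle=0.$$
By (Loc), $\mathrm{cl}(x)(x')$ thus depends on only finitely many components of $x$. So the formula holds on all of $A$.

Suppose that $\mathrm{cl}$ kills $\ell\otimes\pi_k$ for some $\ell\neq0$ in $D$. For $x\in\ell\otimes\pi_k$, there is then a unique $h$ with $\delta h=a$ and $\theta h=b$. Its class modulo $C^0_c$ depends only on $x$, and does so equivariantly. Outside a finite subtree, $h$ is a solution of $\theta h=0$.

The germs of such solutions at the end $\infty$ of $T$ form a representation of the Borel subgroup. It has dimension at most $r(k+1)$, because the regions $\Omega_\varrho$ are connected. By Lemma 4.1(b), the germ of $h$ at $\infty$ vanishes for every $x$. By transitivity of $G$, its germ at every end vanishes.

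The set of ends is compact, so $h$ has finite support. Then $x=0$ in $\Pi$ for all $x\in\ell\otimes\pi_k$, contradicting (1). ∎

If $x\in S$, Proposition 3.2 allows us to take $h\in C^0_0(\mathcal N')$. This gives a bounded form
$$\omega_x=b(x)-\theta h\in M'$$
with class $\mathrm{cl}(x)$. By Lemma 4.3, **$\omega_x\ne0$ whenever $x\ne0$.**

## 5. Cutting the tree: proof of parts 1 and 2

**Proposition 5.1.** *For every line $L\subset D$, we have $S\cap(L\otimes\widehat\pi_k)=0$.*

*Proof.* Suppose first that $M_L=0$. Then $L\otimes\widehat\pi_k\to H$ has dense image, so it is a surjection of free $R$-modules of rank $n$. Its kernel is a direct summand, hence free of rank zero.

Now suppose that $M_L\ne0$ and that $0\ne x\in S\cap(L\otimes\widehat\pi_k)$. Write $a(x)=\delta h$ with $h\in C^0_0(\mathcal N')$, and put $\omega=\omega_x$.

*Step 1: the closure of $M_L$.* Let $\overline M_L$ be the closure of $M_L$ in the Fréchet space $\mathcal P(\Omega)$. It is stable under $G$, hence under $\partial$ by (I5).

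Let $G$ act on polynomials of degree $\le2k+2$ by
$$g^{-1}\phi=(\det g)^{-k-1}(cz+d)^{2k+2}\phi(gz).$$
This representation is irreducible, and $(\phi,f)\mapsto\phi f\in\mathcal N(\Omega)$ is equivariant for $f\in\mathcal P(\Omega)$. The $\phi$ satisfying $\theta(\phi M_L)\subset\overline M_L$ form a subrepresentation, which contains $1$. Therefore
$$\theta(\phi f)\in\overline M_L\qquad(f\in M_L,\ \deg\phi\le2k+2). \tag{2}$$

*Step 2: the cut.* Fix an edge $e$. Let $\chi$ be the indicator function of the vertices on the side of $t(e)$. Let $x_+$ be the sum of the components $x_y$ with $y$ on that side. The essential point is that $x_+$ still lies in $L\otimes\widehat\pi_k$.

By (Loc), the cochains
$$a^\flat=a(x_+)-\delta(\chi h),\qquad b^\flat=b(x_+)-\chi\,b(x)$$
vanish far from $e$ on both sides, so they have finite support. Moreover,
$$\theta a^\flat=\delta\big(b(x_+)-\chi\,\theta h\big)=\delta b^\flat+\delta(\chi\omega).$$
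The cochain $\delta(\chi\omega)$ has value $\omega$ on $e$ and vanishes away from $e$ and $\bar e$.

Since $a^\flat$ represents $\iota(x_+)$, it annihilates $M_L$. Since it has finite support, it also annihilates $\overline M_L$. By (2), for $f\in M_L$ and $\deg\phi\le2k+2$,
$$0=\langle a^\flat,\theta(\phi f)\rangle=\pm\langle\theta a^\flat,\phi f\rangle=\pm\,\mathrm{res}_e\big(\phi\cdot(\omega,f)\,dz\big).$$
This holds for every $e$. The function $(\omega,f)\in\mathcal O(\Omega)$ is $O(|z|_i^{-k-2})$, because both forms are bounded. Lemma 2.2(a), with $j=2k+4$, gives
$$(\omega,f)=0\qquad\text{for all }f\in M_L.$$

*Step 3: the contradiction.* We use the irreducibility of $\mathcal V$ as an equivariant bundle, which also plays a role in [DLB]. Here is a direct argument.

By continuity and Step 1, $(\omega,\partial^sf)=0$ for all $s\ge0$ and $f\in M_L$. Choose $\xi\in X(\mathbb C_p)$ with $\omega(\xi)\ne0$. The function $\eta\mapsto(\omega(\xi),f(\eta))$ has zero Taylor series at $\xi$, so it vanishes on the connected component of $\xi$. As $M_L$ is $G$-stable, (I1) shows that it vanishes everywhere.

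The values of the forms in $M_L$ therefore span a proper $\Delta$-stable subspace of $\rho^\vee\otimes\mathbb C_p$. This subspace is zero, so $M_L=0$, a contradiction. ∎

**Proof of part 1.** The map $\iota_L:L\otimes\widehat\pi_k\to H$ is injective by Proposition 5.1 and has closed image by Proposition 3.1. This gives the exact sequence.

If $B_L=0$, then $\iota_L$ is an isomorphism. By Lemma 4.1(a), $\iota_L^{-1}\iota$ is induced by a linear map $D\to L$. The kernel of that map is a line $L_1$ with $L_1\otimes\widehat\pi_k\subset S$, contradicting Proposition 5.1. Hence $B_L\ne0$.

A linear form on $D$ with kernel $L$ induces a map $p_L:A\to\widehat\pi_k$. By Propositions 4.2 and 5.1, we have an exact sequence
$$0\to S\xrightarrow{\,p_L\,}\widehat\pi_k\to B_L\to0. \tag{3}$$
Thus the irreducible representation $\pi_k$ embeds in $B_L$ with dense image. ∎

**Proof of part 2.** Choose a $J$-stable lattice $\sigma^\circ\subset\sigma$. Let $\widehat\pi_k^\circ\cong(R^\circ)^n$ be the completion of $\text{c-Ind}_J^G\sigma^\circ$, and let $\Theta$ be its image in $B_L$. By Proposition 3.1, $p_L(S)\cap\widehat\pi_k^\circ$ is free of rank $n$ over $R^\circ$. Since $\Theta$ is torsion-free, reduction gives an exact sequence of $\Lambda$-modules
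$$0\to\Lambda^n\to\text{c-Ind}_J^G(\sigma^\circ/\varpi_E)\to\Theta/\varpi_E\to0, \tag{4}$$
whose middle term is also isomorphic to $\Lambda^n$. The surjection is $G$-equivariant. Its kernel is finitely generated under $\Gamma$, hence under $G$. ∎

## 6. Proof of part 3

Let $v_0$ be the standard vertex, $t=\mathrm{diag}(\varpi^{-1},1)$ and $v_m=t^mv_0$. For $m\ge1$, let $y_m$ be $v_m$ or the edge $[v_{m-1},v_m]$, according to whether we are indexing by vertices or by edges. Then $y_m=t^{m-1}y_1$. The orbit $Ky_m$ consists of all vertices, respectively edges, at distance $m$ from $v_0$.

Suppose that the class of $a\in C^1_c(\mathcal N')$ vanishes in $B_L$. By part 1, its class in $H$ is $\iota(x)$ for some $x\in L\otimes\widehat\pi_k$. We claim that $x$ has finite support. This is analogous to Pei's equality $\widehat\pi^{\rm an}=\pi$ for $\mathrm{GL}_2(\mathbb Q_p)$.

By Lemma 4.1(c), some finite sum $\zeta=\sum_i\lambda_i(\bar u(b_i)-1)$, with each $\bar u(b_i)$ fixing $y_1$, acts as the identity on $\sigma_{y_1}$. For $y=gy_m$ with $g\in K$, let $\zeta_y$ be the conjugate of $\zeta$ by $gt^{m-1}$. It acts as the identity on $\sigma_y$. The group elements occurring in it are the $g\,\bar u(\varpi^{m-1}b_i)\,g^{-1}$, which fix $y$ and tend uniformly to $1$ as $m\to\infty$.

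By (I5), for large $m$ the operator $\zeta_y$ has norm $<1$ on each $\mathcal N'(U_e)$ with $e$ in the support of $a$. So $\zeta_y^sa\to0$ as $s\to\infty$. Since $\iota_L$ is a topological embedding, $\zeta_y^sx\to0$. But the $y$-component of $\zeta_y^sx$ is $x_y$ for all $s$. Hence $x_y=0$, which proves the claim.

Now $a-a(x)$ has finite support and equals $\delta h$ with $h\in C^0_0(\mathcal N')$. On each half-tree outside a large ball, $h$ is a section whose norm tends to zero. It vanishes there by Lemma 2.2(c). Thus $h$ has finite support, and the class of $a$ in $\Pi$ is $x\in L\otimes\pi_k$. So $a$ vanishes in $\Pi_L$. ∎

## 7. Proof of part 4

Let $\sigma_0\subset\pi_k$ be $\sigma_{v_0}$ in the vertex case. In the edge case, let it be the sum of the $\sigma_y$ over the edges at $v_0$. It is finite-dimensional and $K$-stable, and $(\sigma_0)_{N_0}=0$ by Lemma 4.1(c). By Nakayama's lemma and transposition, some finite sum
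$$\zeta=\sum_i\lambda_i(u_i-1),\qquad u_i\in N_0,$$
acts as the identity on $\sigma_0^*$. Put $C_\zeta=\max|\lambda_i|$, and give $\sigma_0^*$ a $K$-invariant norm.

Let $Y$ be one of $\widehat\pi_k$, $C^0_0(\mathcal N')$, $C^1_0(\mathcal N')$. Let $Y_m$ be the sum of its components indexed by $Ky_m$.

**Lemma 7.1.** *For all sufficiently large $m$, we have $(\sigma_0^*\otimes Y_m)^K=0$, and every continuous cocycle $c:K\to\sigma_0^*\otimes Y_m$ is the coboundary of a vector of norm at most $\max(1,C_\zeta)\|c\|$.*

*Proof.* The stabilizer of $y_m$ in $K$ is $K_m=\bar u(\varpi^m\mathcal O_F)P_0$, where $P_0$ is the upper triangular subgroup of $K$. We apply Shapiro's lemma, whose usual formulas do not increase norms. It suffices to treat $K_m$ acting on $V=\sigma_0^*\otimes Y_{y_m}$.

Conjugate by $t^{m-1}$ and use (I5), or continuity of $\sigma$. We obtain two estimates.

* $N_0$ acts on $Y_{y_m}$ by operators tending uniformly to the identity as $m\to\infty$. So $\zeta$ is an isometric automorphism of $V$ for large $m$. In particular, $V^{N_0}=0$.
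* There is $m_0$, independent of $m$, such that $\|g-1\|_V\le|p|$ for $g\in\bar u(\varpi^{m+m_0}\mathcal O_F)$.

For such $g$, we have $\|c(g^{p^s})\|\le|p|^s\|c\|$. Hence there are constants $\varepsilon_m\to0$ such that every cocycle satisfies
$$\|c(\bar u(w))\|\le\varepsilon_m\|c\|\qquad(w\in\varpi^{2m}\mathcal O_F). \tag{5}$$

Subtract from $c$ the coboundary of $\zeta^{-1}\sum\lambda_ic(u_i)$. We then have $\sum\lambda_ic(u_i)=0$, and we show that $c=0$.

For $u\in N_0$, commutativity gives $\zeta c(u)=(u-1)\sum\lambda_ic(u_i)=0$. So $c$ vanishes on $N_0$. Since $N_0$ is normal in $P_0$, we get $c(P_0)\subset V^{N_0}=0$.

For $w\in\varpi^m\mathcal O_F$ and $b\in\mathcal O_F$, we have
$$u(b)\bar u(w)\in\bar u\Big(\frac w{1+bw}\Big)P_0=\bar u(w)\bar u(w_1)P_0$$
with $w_1\in\varpi^{2m}\mathcal O_F$. Hence $(u(b)-1)\,c(\bar u(w))=\bar u(w)\,c(\bar u(w_1))$. By (5),
$$\|c(\bar u(w))\|=\|\zeta c(\bar u(w))\|\le C_\zeta\varepsilon_m\|c\|.$$
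Since $c$ is right $P_0$-invariant, $\|c\|\le C_\zeta\varepsilon_m\|c\|$. So $c=0$ for large $m$. ∎

A continuous cocycle $K\to\sigma_0^*\otimes Y$ has compact image, so its components tend uniformly to zero. By Lemma 7.1, it is cohomologous to a cocycle with values in finitely many components.

**Lemma 7.2.** *We have $\mathrm{Hom}_G(\pi_k,H)=D$ and $\mathrm{Hom}_G(\pi_k,B_L)=D/L$.*

*Proof.* Let $\phi\in(\sigma_0^*\otimes H)^K$, and lift it to $\tilde\phi\in\sigma_0^*\otimes C^1_0(\mathcal N')$. By Proposition 3.2, $g\tilde\phi-\tilde\phi=\delta c(g)$ for a continuous cocycle $c$. After changing the lift, we may assume that $c$ takes values in finitely many components.

The distant components of $\tilde\phi$ are then $K$-invariant, so they vanish by Lemma 7.1. Hence $\phi$ comes from a $K$-map $\sigma_0\to\Pi$.

For small $b$, the operator $(u(b)-1)^{k+1}$ kills $\sigma_0$. Divide by $b^{k+1}$ and let $b\to0$. By (I5), the image of $\sigma_0$ in $\Pi$ annihilates $\partial^{k+1}\mathcal V(\Omega)=\theta\mathcal N(\Omega)$. So every $K$-map $\sigma_0\to H$ lands in $\iota(D\otimes\pi_k)$.

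The Lie algebra of $K$ is semisimple. By Weyl's theorem and averaging, continuous $H^1$ of $K$ vanishes on finite-dimensional representations. With Lemma 7.1 this gives $H^1_{\rm cont}(K,\sigma_0^*\otimes\widehat\pi_k)=0$. By part 1, every $K$-map $\sigma_0\to B_L$ therefore lifts to $H$, and so lands in $(D/L)\otimes\pi_k$.

Finally, $\sigma_0$ generates $\pi_k$ and $\mathrm{End}_G(\pi_k)=E$. Thus the natural maps from $D$ and $D/L$ to the two Hom spaces are surjective. They are injective by part 1. ∎

**Lemma 7.3.** *We have $\mathrm{End}_G(H)=E$ and $\mathrm{End}_G(S)=E$.*

*Proof.* By Lemma 7.2 and density, an endomorphism of $H$ is induced by some $\psi\in\mathrm{End}(D)$ with $(\psi\otimes1)S\subset S$. Suppose $\psi$ is not scalar. After extending $E$ and subtracting an eigenvalue, we may assume that $\psi$ has rank one. Proposition 5.1 for the line $\mathrm{im}\,\psi$ gives $(\psi\otimes1)S=0$. The same proposition for $\ker\psi$ then gives $S=0$, which is absurd.

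For the second assertion we use the pairing of Lemma 4.3. This duality is a Banach analogue of the one in [LSW]. In dual $R$-bases, the pairing is the standard one on $c_0(\Gamma,E^{2n})$. Hence every $R$-linear endomorphism of $A$ has an $R$-linear adjoint on $A'$. Applying this to a projector onto $S$ shows that $S^\perp\subset A'$ is a direct summand of rank $n$.

For $x\in S$ and $x'\in A'$, continuity gives $[x,x']=\langle\iota'(x'),\omega_x\rangle$. So $S'\subset S^\perp$. Both are direct summands of rank $n$, so they are equal by Proposition 3.1. We obtain a nondegenerate invariant pairing $S\times H'\to E$.

Given $\alpha\in\mathrm{End}_G(S)$, extend it by zero on an $R$-linear complement. Its adjoint preserves $S'$ and induces a continuous endomorphism of $H'$ adjoint to $\alpha$. By nondegeneracy this endomorphism is $G$-equivariant, hence scalar. Therefore $\alpha$ is scalar. ∎

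**End of the proof of part 4.** Lemma 7.2 and the density of $\pi_k$ give the first two assertions.

Suppose there is a nonzero map $B_L\to B_{L_1}$ with $L_1\neq L$. By Lemma 7.2, its composite with $\widehat\pi_k\to B_L$ is a nonzero multiple of the quotient map $\widehat\pi_k\to B_{L_1}$. By (3), $p_L(S)\subset p_{L_1}(S)$.

Thus $(p_{L_1}|_S)^{-1}p_L$ is a continuous $G$-endomorphism of $S$. By Lemma 7.3 it is a scalar $\lambda$. The map $p_L-\lambda p_{L_1}$ then kills $S$, although it is induced by a nonzero linear form on $D$. This contradicts Proposition 5.1. ∎

## 8. Proof of part 5

The idea of deducing non-admissibility from finite presentation comes from [CDN2]. We use three results about smooth mod $p$ representations of $\mathrm{GL}_2(F)$ with a central character.

* An admissible finitely presented representation has finite length, and all its subquotients are admissible and finitely presented (Vignéras [Vi, Théorème 6], building on work of Hu).
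* If $F\ne\mathbb Q_p$, an irreducible supersingular representation over $\overline{\mathbb F}_p$ is not finitely presented (Schraen [Sc] for quadratic $F$; Wu [Wu, Theorem 1.1] in general).
* Every other irreducible representation over $\overline{\mathbb F}_p$ is a character, a twist of the Steinberg representation $\mathrm{St}$, or a principal series [BL].

Let $d=[F:\mathbb Q_p]\ge2$, and suppose that $B_L$ is admissible. Then $\Theta/\varpi_E$ is nonzero, admissible and finitely presented. After a finite extension of $\kappa$, its Jordan–Hölder factors are absolutely irreducible. So $V=(\Theta/\varpi_E)\otimes\overline{\mathbb F}_p$ has finite length and no supersingular factor.

*Step 1: some factor of $V$ is not a Steinberg twist.* Consider the additive invariant
$$\chi_\Gamma=\dim H_0(\Gamma,-)-\dim H_1(\Gamma,-).$$
By (4), $\chi_\Gamma(V)=0$. On the other hand, finitely supported cochains on the tree give a free resolution
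$$0\to C^0_c(T,\overline{\mathbb F}_p)\to C^1_c(T,\overline{\mathbb F}_p)\to\mathrm{St}\to0.$$
Hence $\chi_\Gamma$ of any Steinberg twist is the number of edges of $\Gamma\backslash T$ minus the number of vertices. This is positive, since every vertex has valency at least three. So the factors cannot all be Steinberg twists.

*Step 2: homology of $N$.* We regard $N$ as a discrete group. The computation is a homological counterpart of Hauseux's computation of derived ordinary parts [Ha]. Since $N$ is divisible, $H_1(N,\overline{\mathbb F}_p)=0$.

Put $N_m=u(p^m\mathcal O_F)$. Then
$$C_c^\infty(N,\overline{\mathbb F}_p)=\varinjlim_m\text{c-Ind}_{N_m}^N\overline{\mathbb F}_p.$$
By Shapiro's lemma, its homology is the limit of the $H_i(N_m,\overline{\mathbb F}_p)$ under transfer.

In degree $0$, transfer is multiplication by $p^d$, hence zero. In degree $1$, it is induced by the map $p^m\mathcal O_F\to p^{m+1}\mathcal O_F$, $b\mapsto p^db$. Since $d\ge2$, this is zero after tensoring with $\overline{\mathbb F}_p$. So $H_0$ and $H_1$ of $C_c^\infty(N,\overline{\mathbb F}_p)$ both vanish.

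As an $N$-module, a Steinberg twist is $C_c^\infty(N,\overline{\mathbb F}_p)$, and a principal series is an extension of the trivial module by it. Thus every factor of $V$ has $H_1(N,-)=0$, and every non-Steinberg factor has one-dimensional coinvariants. By Step 1,
$$H_1(N,\Theta/\varpi_E)=0,\qquad 0<s:=\dim_\kappa(\Theta/\varpi_E)_N<\infty.$$

*Step 3: lifting to characteristic zero.* By induction, $(\Theta/\varpi_E^m)_N$ has length $ms$. It is generated by $s$ elements, so it is free of rank $s$ over $\mathcal O_E/\varpi_E^m$. In the limit we obtain a nonzero $N$-invariant map $\Theta\to\mathcal O_E^s$, and hence a nonzero continuous $N$-invariant linear form on $B_L$.

Its restriction to the dense subspace $\pi_k$ is nonzero. This contradicts $(\pi_k)_N=0$ and completes the proof of the Theorem. ∎
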